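\documentclass[12pt]{article}

\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\ex{\ensuremath{\mathrm{ex}}}
\newcommand\LL{\mathsf{L}}
\newcommand\CC{\mathsf{C}}
\newcommand\via[1]{\xrightarrow{#1}}

\title{Rainbow Tur\'an problems for almost spanning\\ paths and trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The {\it rainbow Tur\'an number} $\ex^*(n,F)$ is the largest size of an $n$-vertex graph that can be properly edge-colored so that every copy of $F$ repeats a color. We prove that $\ex^*(n,T)\le kn/2$ whenever $T$ is a tree with $k$ edges and maximum degree $\Delta$, and $n\le(1+\Delta^{-C})k$, where $C$ is an absolute constant. This determines $\ex^*(n,P_l)$ for infinitely many pairs $(n,l)$ with $l$ large. It also shows that every large properly edge-colored $K_n$ contains a rainbow copy of every tree with $n-1$ vertices and maximum degree at most $n^c$. For such trees, this proves a conjecture of Montgomery, Pokrovskiy and Sudakov with the best possible constant.
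\end{abstract}

\section{Introduction}

A subgraph of an edge-colored graph is {\it rainbow} if no two of its edges have the same color. Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV} asked how many edges a properly edge-colored graph of order $n$ can have if it contains no rainbow copy of a given graph $F$. The answer is denoted by $\ex^*(n,F)$. Johnston, Palmer and Sarkar~\cite{JPS} found it for forests of stars, and gave bounds for paths. For paths and other trees, an exact answer is difficult even when the host is a clique barely larger than the tree. For paths, this case is Andersen's conjecture~\cite{A}, which was only recently proved for large cliques~\cite{BMMP}.

In this paper we prove the bound $\ex^*(n,T)\le kn/2$, which is sharp for paths, for all $k$-edge trees of moderate maximum degree when $n$ is close to $k$. Apart from standard concentration inequalities, the proof is self-contained. In particular, it gives a new proof of Andersen's conjecture for large $n$, which does not use Montgomery's theorem on transversals in Latin squares~\cite{M}.

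\section{Paths and trees}

Let $P_l$ be the path with $l$ edges. It was shown in~\cite{JPS} that $\ex^*(n,P_l)\le\lceil\frac{3l-2}{2}\rceil n$, and Ergemlidze, Gy\H ori and Methuku~\cite{EGM} lowered this to $(\frac{9l}{7}+2)n$. Johnston and Rombach~\cite{JR} gave constructions with $ln/2$ edges for all $l\ge3$. These are optimal for $l=3,4$~\cite{JPS} and $l=5$~\cite{H}, and asymptotically optimal among regular graphs~\cite{BFMPY}.

The bound $ln/2$ would imply that every properly edge-colored $K_n$ has a rainbow path on $n-1$ vertices, as Andersen conjectured. Alon, Pokrovskiy and Sudakov~\cite{APS} obtained $n-o(n)$ vertices, and Bowtell, Montgomery, M\"uyesser and Pokrovskiy~\cite{BMMP} obtained $n-1$ for large $n$. Less is known for other trees. Montgomery, Pokrovskiy and Sudakov~\cite{MPS} found a rainbow copy of every tree on $n-o(n)$ vertices, and conjectured that $o(n)$ can be replaced by an absolute constant. M\"uyesser and Pokrovskiy~\cite{MP} obtained exact results for trees of bounded degree when the coloring is the addition table of an abelian group. Our main result is the following.

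\begin{theorem}\label{main}
There is a constant $C$ such that, if $T$ is a tree with $k\ge2$ edges and maximum degree $\Delta$, and $n\le(1+\Delta^{-C})k$, then
\[
\ex^*(n,T)\le\frac{kn}{2}.
\]
\end{theorem}

Taking $k=n-2$ and $c=1/(2C)$ gives the next statement.

\begin{theorem}\label{clique}
There is $c>0$ such that, for sufficiently large $n$, every properly edge-colored $K_n$ contains a rainbow copy of every tree with $n-1$ vertices and maximum degree at most $n^c$.
\end{theorem}

Here $n-1$ cannot be replaced by $n$, by an example of Maamoun and Meyniel~\cite{MM}. Their idea, which was also used in~\cite{JR}, shows that Theorem~\ref{main} is often exact.

\begin{theorem}
There is $\varepsilon>0$ such that $\ex^*(n,P_l)=ln/2$ whenever $n$ is a power of $2$ and $(1-\varepsilon)n\le l\le n-4$.
\end{theorem}
\begin{proof}
Take $\varepsilon=2^{-C-2}$, so that the upper bound follows from Theorem~\ref{main}. Write $n=2^j$ and $t=n-1-l$, so that $3\le t\le n/4$. Choose $t-2$ nonzero vectors in $\mathbb F_2^j$ with sum $\sigma\ne0$, and then two further nonzero vectors with sum $\sigma$. The other $l$ nonzero vectors form a set $A$ with sum zero. Join $x$ and $y$ in color $x+y$ whenever $x+y\in A$. This graph has $ln/2$ edges, and all its rainbow walks of length $l$ are closed.
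\end{proof}

We do not determine $\ex^*(n,P_l)$ when $n$ is much larger than $l$, nor do we settle the conjecture of~\cite{MPS} for trees of very large maximum degree.

The rest of the paper proves Theorem~\ref{main}. Let $C_0$ be a large integer, and set $D=\Delta^{C_0}$ and $C=10^6C_0$. Constants implied by $O(\cdot)$ are absolute, and $D$ is large compared with all of them. Let $G$ be a graph with $n\le(1+D^{-10^6})k$ vertices and more than $kn/2$ edges, with a proper edge-coloring $\chi$. By passing to a minimal such subgraph, we may assume that all degrees exceed $k/2$. Since $n\ge k+2$, we have
\begin{equation}\label{setup}
n\ge D^{10^6},\qquad n-k\le D^{-10^6}n,\qquad \binom n2-e(G)\le D^{-10^6}n^2.
\end{equation}
Let $\rho_c$ be the proportion of vertices that meet an edge of color $c$, and put
\[
\kappa=\frac{2}{n^2}\sum_{e\in E(G)}(1-\rho_{\chi(e)}).
\]
It suffices to prove the following two lemmas.

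\begin{lemma}\label{small}
If $\kappa\ge D^{-60}$, then $G$ contains a rainbow copy of $T$.
\end{lemma}

\begin{lemma}\label{large}
If $\kappa<D^{-60}$, then $G$ contains a rainbow copy of $T$.
\end{lemma}

In the first case there are colors to spare, and the proof is a simple model for the second, where the main new idea appears. The next two sections contain the tools we need.

\section{Forests of stars and bare paths}

If $G$ has too few popular colors, we will collect the others on a forest of stars. Unlike in~\cite{JPS}, the forest may have linear size, but we are free to choose its shape.

\begin{lemma}\label{stars}
Let $1\le u\le n/16$. Every properly edge-colored graph with at most $n$ vertices and more than $(u-1)n/2$ edges contains a rainbow forest with $u$ edges whose components have one or two edges.
\end{lemma}
\begin{proof}
We use induction, the case $u=1$ being clear. If some vertex has degree at least $3u$, delete it, find a forest with $u-2$ edges, and add two edges at this vertex. If some color has at least $2u$ edges, delete them, find a forest with $u-1$ edges, and add a disjoint edge of this color. Otherwise, each edge shares a vertex or a color with at most $8u\le n/2$ edges, and we can choose a rainbow matching of size $u$ greedily.
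\end{proof}

A {\it leaf slot} is a pendant edge of $T$. A {\it path slot} is a path in $T$ with $10D$ vertices, all of degree $2$ in $T$. The next lemma is a version of a well-known observation of Krivelevich~\cite{K}.

\begin{lemma}\label{slots}
For $2\le j\le100$, there is a subtree $T_1$ with at most $n/D^{j-1}$ vertices, joined to $T-T_1$ by a single edge, which contains at least $n/D^{j+8}$ slots of the same kind, at distance at least $6$ from each other and from $T-T_1$.
\end{lemma}
\begin{proof}
Root $T$ at a leaf, and let $T_1$ be a minimal subtree that consists of a vertex and its descendants and has order $n_1\ge n/D^j$. Then $n_1\le n/D^{j-1}$. If $T_1$ has fewer than $n_1/(100D)$ leaves, then at least $0.9n_1$ of its vertices have degree $2$, and they form at most $n_1/(50D)$ paths. These contain at least $n_1/(100D)$ disjoint path slots. So in any case we have at least $n_1/(200D)$ slots of one kind. Each is within distance $5$ of $O(D^6)$ others, and $O(D^6)$ are within distance $5$ of $T-T_1$. Now choose greedily.
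\end{proof}

\section{Almost spanning forests}

Most of $T$ will be embedded at random, according to weights on the edges. Given a function $x$ on the edges of a graph, we write $x[u]=\sum_v x(uv)$ for a vertex $u$, and $x[c]=2\sum_{\chi(e)=c}x(e)$ for a color $c$. We regard $x$ as zero on non-edges.

\begin{lemma}\label{balance}
Let $\beta>0$ be sufficiently small, and let $H$ be a graph of order $N$ and minimum degree at least $(1-\beta)N$. For every $a:V(H)\to[-\alpha,\alpha]$ there is a function $x$ on $E(H)$ with $|x|=O(\alpha/N)$ and $x[u]=a(u)$ for all $u$.

Suppose also that $H$ is properly colored with between $(1-\beta)N$ and $(1+\beta)N$ colors, each meeting at least $(1-\beta)N$ vertices. Then we may further require $x[c]=b(c)$ for all $c$, where $b$ is any function with $|b|\le\alpha$ and $\sum_c b(c)=\sum_u a(u)$.
\end{lemma}
\begin{proof}
Let $\bar a$ be the mean of $a$, and put $x(uv)=(a(u)+a(v)+b(\chi(uv))-2\bar a)/N$, taking $b\equiv\bar a$ for the first part. This satisfies each required equation up to an error $O(\beta\alpha)\le\alpha/2$. In the second part, the errors at the vertices and at the colors have the same sum. So we may correct the errors in the same way, repeat, and sum the resulting geometric series.
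\end{proof}

Set $\theta=n^{-1/100}$. Let $H$ be a subgraph of $G$ of order $N\ge n/2$ whose colors lie in a set $S$, and let $F$ be a forest of maximum degree at most $D$. Suppose that at most $D^3$ vertices of $F$, including at least one in each component, are {\it anchored}. This means that each of them is assigned up to three vertices of $G$ outside $H$, called its {\it anchors}. We assume that every anchor sends at least $0.9N$ edges with colors in $S$ to $V(H)$.

\begin{lemma}\label{bulk}
Suppose that $\pi:E(H)\to[0,2/N]$ satisfies $\pi[u]=1$ and $\sum_v|\pi(uv)-1/N|\le1/D$ for all $u\in V(H)$. Suppose also that $|F|\,\pi[a]\le(1-\theta)N$ for all $a\in V(H)\cup S$. Then $F$ can be embedded in $H$ so that each anchored vertex is adjacent to its anchors, and so that these edges and the edges of $F$ all have different colors from $S$.
\end{lemma}

We give weights to the vertices and colors, and arrange that the weights are martingales. This device is familiar from coloring problems; see for instance~\cite{BSVW}.

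\begin{proof}
Root each component at an anchored vertex. We define the embedding $\phi$ one vertex at a time, each vertex $z$ coming after its parent $z^-$. Every $a\in V(H)\cup S$ has a weight $w(a)$, which starts at $1$ and becomes $0$ when $a$ is used.

An anchored vertex is put at any unused vertex for which the required edges exist and have unused colors in $S$. For any other vertex $z$, put $y=\phi(z^-)$, and choose $\phi(z)=u$ with probability proportional to $\pi(yu)w(u)w(\chi(yu))$. If $q(a)$ is the probability that this step uses $a$, and it does not do so, divide $w(a)$ by $1-q(a)$. Thus random steps preserve the expectation of each weight.

A vertex $u$, together with another vertex or a color $a$, determines at most one edge of $H$ at $u$. Let $f_a(u)$ be $N$ times its $\pi$-weight, or $0$ if there is no such edge. Let $u*a$ be its color if $a$ is a vertex, and its other end if $a$ is a color. Then $0\le f_a\le2$, and the mean of $f_a$ is $\pi[a]$. Let $J$ be minimal with $D^{-J}\le\theta/10$. Viewing $\pi$ as a symmetric stochastic matrix, our hypothesis gives
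\begin{equation}\label{mix}
\pi^Jf_a\le\pi[a]+\theta/5.
\end{equation}
We follow the values of these sums:
\begin{enumerate}
\item[(a)] $\frac1N\sum_u w(u)\prod_{y\in Y}w(\chi(yu))$, where $Y$ is a set of at most four anchors or vertices of $H$, and $u$ runs over their common neighbors in $H$ (using edges of $H$, or edges to anchors with colors in $S$);
\item[(b)] $\sum_u\pi(yu)f(u)w(u)w(\chi(yu))$, where $y\in V(H)$, and $f=1$ or $f=\pi^jf_a$ with $j\le J$;
\item[(c)] $\sum_u\pi(yu)f_a(u)w(u)w(\chi(yu))w(u*a)$, where $y\in V(H)$ and $a\ne y$.
\end{enumerate}
Stop if a weight exceeds $W=2/\theta$, or if one of these sums moves more than $n^{-1/3}$ from its initial value. Until then the next step is always possible, since the sums (a) start above $1/2$, and the normalizing sums in the random steps are $1+O(n^{-1/3})$. Also $q(a)\le q_0=4W^2/N$. We show that, with high probability, we never stop.

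In one step the weights change by $O(W)$ in total. Each weight occurs in at most five terms of each sum, so each sum changes by $O(W^5/N)$. A term is a multiple of a product of distinct weights. In a random step its expectation is multiplied by $1+O(q_0^2)$, unless it involves a vertex $v$ together with the color $\chi(\phi(z^-)v)$, in which case the factor is $1+O(q_0)$. For a given term, properness allows this for only $O(1)$ vertices $\phi(z^-)$, and hence in $O(D)$ steps. The expected changes and the anchored steps therefore contribute
\[
O\big(W^5(nq_0^2+Dq_0+D^3/N)\big)=O(n^{-0.9})
\]
in total. By Azuma's inequality and a union bound, with high probability no sum makes us stop.

Now fix $a$, and consider any time at which $a$ is unused. Write $w_z$ for the weights just before $z$ is embedded. A random step lowers $1/w(a)$ by $q(a)/w(a)$, so
\[
\frac1{w(a)}\ge1-(1+O(n^{-1/3}))\frac AN,\qquad\text{where}\quad A=\sum_z f_a(\phi(z^-))\,w_z(\phi(z^-)*a).
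\]
Here and below, sums are over the vertices embedded so far (omitting roots in $A$). Let $d_j(z)\le D^j$ be the number of descendants of $z$ at distance $j$, so that $\sum_z d_j(z)\le|F|$.

Follow each quantity $f_a(\phi(z^-))w(\phi(z^-)*a)$ from just after $z^-$ is embedded until just before $z$ is embedded. In a random step, the total change in these quantities has mean zero and size $O(DW)$. In an anchored step it is not positive. Also, no single step multiplies a weight by more than $1+2q_0$. So Azuma's inequality gives the first line below. The second follows from Azuma's inequality and (c), which shows that, if $z$ is not anchored, the conditional expectation of $f_a(\phi(z))w_z(\phi(z)*a)$ is $(\pi f_a)(\phi(z^-))+O(n^{-1/3})$. The third follows by repeating this argument $J-1$ times, using (b):
\begin{align*}
A&\le\sum_z d_1(z)f_a(\phi(z))\,w_z(\phi(z)*a)+O(n^{3/4})\\
&\le\sum_z d_2(z)(\pi f_a)(\phi(z))+O(n^{3/4})\\
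&\le\sum_z d_{J+1}(z)(\pi^Jf_a)(\phi(z))+O(Jn^{3/4}).
\end{align*}
All the terms and increments here are $O(n^{1/50})$. So the anchored vertices contribute negligibly, and with high probability the inequalities hold for all $a$ at all times. By~(\ref{mix}), $A\le(1-0.7\theta)N$, so $w(a)\le W$, as required.
\end{proof}

\section{Small color classes}

Here we reserve some colors, and use them to swap the last few vertices into the embedding. Such swaps were used by B\"ottcher, Montgomery, Parczyk and Person~\cite{BMPP}.

\begin{proof}[Proof of Lemma~\ref{small}]
Call a vertex {\it regular} if its degree is at least $(1-D^{-1000})n$. By~(\ref{setup}), at most $D^{-1000}n$ vertices are irregular. Reserve each color independently with probability $q=D^{-64}$. For distinct regular vertices $v$ and $p$, say that a triple $(u,w,u')$ of further regular vertices {\it suits} $(v,p)$ if $uw,wu',vu,vu',pw$ are edges of five different colors, of which exactly the last three are reserved. At least $0.9n^3$ triples give five edges of different colors, and each color is involved in at most $5n^2$ of them. By the inequalities of McDiarmid and Chernoff, we may assume that every pair is suited by at least $q^3n^3/2$ triples, and that every vertex meets at most $2qn$ reserved colors.

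Choose $M=\lfloor n/D^{200}\rfloor$ paths $uwu'$ in turn, each uniformly among those with regular vertices and unreserved colors that share no vertex or color with earlier paths. The earlier paths exclude $O(Mn^2)$ triples, so each path suits a given pair with conditional probability at least $q^3/4$. We may therefore assume that every pair is suited by at least $q^3M/8$ of the paths.

Apply Lemma~\ref{slots} with $j=65$. Place each path in its own slot; in a leaf slot, use only $uw$, with $w$ as the leaf. Place each irregular vertex in a further slot, and embed its neighbors greedily at regular vertices, using the minimum degree of $G$. Then embed the rest of $T_1$ greedily. All of this can be done with distinct unreserved colors, since each of the at most $D$ embedded neighbors of a vertex rules out $O(n/D^{64})$ choices.

Let $H$ consist of the $N$ unused vertices, and the edges between them whose colors are unused and unreserved. Its minimum degree is at least $(1-\beta)N$, where $\beta=10D^{-64}$. Put $\eta=D^{-2}$, $d(e)=1-\rho_{\chi(e)}$ and $f(u)=\frac1N\sum_{uv\in E(H)}d(uv)$. Then $0\le f\le1$, and $f$ has mean $\bar f=\kappa+O(\beta)$. Define
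\[
\pi_0(uv)=\frac1N\Big(1+\eta\big(d(uv)-f(u)-f(v)+\bar f\big)\Big).
\]
We have $\pi_0[u]=1+O(\beta)$. A color $c$ of $H$ meets $(\rho_c+O(\beta))N$ vertices, and the sum of $f$ over these is at least $(\bar f-(1-\rho_c)-O(\beta))N$. Consequently,
\[
\pi_0[c]\le\rho_c+3\eta(1-\rho_c)-\eta\bar f+O(\beta)\le1-\eta\kappa+O(\beta).
\]
By Lemma~\ref{balance}, changing each weight by $O(\beta/N)$ gives $\pi$ with $\pi[u]=1$ and $\pi[c]\le1-D^{-63}\le1-\theta$.

Delete $\lceil\theta n\rceil$ leaves outside $T_1$ from $T$, one after another. Lemma~\ref{bulk} extends our embedding to the remaining tree. Now restore the deleted vertices in reverse order. To attach a new leaf at $p$, take any unused vertex $v$, and a path $uwu'$ that suits $(v,p)$, such that neither the path nor its three reserved colors have been used in an earlier swap. This is possible, since each earlier swap rules out at most $10$ paths. Put $v$ in place of $w$, and use $w$ as the new leaf.
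\end{proof}

\section{Large color classes}

We now prove Lemma~\ref{large}. Here there may be only one vertex and one color to spare. We will build small {\it switches} into the embedding. A switch absorbs two objects that were set aside in advance, and releases two others. With many switches to choose from, we have a fair chance of releasing an object that we need. Its partner then determines the next object that we need, and so on. In this way a single free choice steers a whole chain of switches, and each step of the chain uses up something left over.

Switchers, and the idea of using up a leftover while carrying a bounded remainder, are central to Montgomery's proof~\cite{M}. Gadgets that release colors on demand were used for Cayley graphs in~\cite{BBKMM}. Our switches are given by explicit formulas that work in any proper coloring, so we need no analysis of its algebraic structure.

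\subsection*{Preparation}

Put $\varepsilon=D^{-20}$, and call a color $c$ {\it large} if $\rho_c\ge1-\varepsilon$. Since $\kappa<\varepsilon^3$, all but $\varepsilon^2n^2$ pairs of vertices are edges of large colors. So the number $s$ of large colors satisfies $(1-3\varepsilon^2)n\le s\le(1+2\varepsilon)n$. In this section, a vertex is {\it regular} if it meets at least $(1-\varepsilon)n$ large colors. At most $3\varepsilon n$ vertices are irregular. If $s\le k$, then more than $(k-s)n/2$ edges have colors that are not large, and Lemma~\ref{stars} gives a rainbow forest of stars consisting of $k+1-s$ such edges. Otherwise, let this forest be empty.

Apply Lemma~\ref{slots} with $j=4$. We speak of the {\it leaf case} or the {\it path case}, according to the kind of slots obtained. A {\it hole} is a leaf slot whose leaf is left unembedded, or a subpath of a path slot whose interior is left unembedded.

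In the leaf case, put $U=V(T_1)$. In the path case, let $\ell_1,\ell_2$ be the ends of a longest path in $T$, with neighbors $t_1,t_2$; by~(\ref{setup}) these are far apart. Let $U$ consist of $T_1$, $t_1$, $t_2$ and all neighbors of $t_1$ and $t_2$. Discard the slots within distance $5$ of $t_1$ or $t_2$. In two of the other slots, choose {\it special holes} $I_1$ and $I_2$, with $11$ and $17$ interior vertices respectively.

Place each of our stars, and each remaining irregular vertex, at its own slot, using one adjacent vertex of $T$ if necessary. Embed all the neighbors of these vertices greedily at regular vertices, with new colors. In the path case, also embed one end of each special hole, and the neighbors of each $t_i$ other than $\ell_i$, at regular vertices. We have now embedded $v_0=O(D\varepsilon n)$ vertices and $e_0\le v_0$ edges, and every embedded vertex with an unembedded neighbor is regular.

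Choose a set $V$ of $k+2-v_0$ unused vertices, and a set $S$ of $k+1-e_0$ unused large colors. The forest of stars ensures that $S$ exists. We will use only these {\it elements} from now on, so that
\begin{equation}\label{count}
\text{we have one more vertex and one more color than we need.}
\end{equation}
Put $\delta=D^{-17}$. Every regular vertex sends at least $(1-\delta)n$ edges with colors in $S$ to $V$, and every color in $S$ meets at least $(1-\delta)n$ vertices in $G[V]$.

For $v\in V$ and $a\in S$, write $v\cdot a$ for the vertex of $V$ joined to $v$ in color $a$, if there is one. We regard $\chi(uv)$ as undefined unless $uv$ is an edge with a color in $S$. A {\it random} vertex or color takes each value in $V$ or $S$ with probability $1/n$, and is otherwise undefined.

\subsection*{Switches}

In the leaf case, a {\it link} $(x,y)$ consists of an unused vertex $x$ and the embedded vertex $y$ of a hole. In the path case, it is a path $xmy$ whose vertices and colors are not used in the embedding.

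Each switch belongs to a {\it core}. A switch is {\it installed} in one or two slots as part of the embedding. It can later be {\it flipped}, which absorbs the core and releases other elements. Many switches will belong to the same core, and exactly one of them will be flipped. There are three kinds.

\medskip\noindent{\bf Link switches.} The core is a link $(e,e')$. Take random colors $a,b$, and put
\[
u=e\cdot a,\qquad x=u\cdot b,\qquad u'=e'\cdot b,\qquad y=u'\cdot a.
\]
In the leaf case, we install the pendant edges $ux$ and $yu'$, with leaves $x$ and $u'$. Flipping replaces them by $ue$ and $e'u'$. In the path case, we also take a random vertex $m$, and install the path $uxmyu'$. Flipping replaces $xmy$ by the core. In both cases $a$ and $b$ are still used once each, and the link $(x,y)$ is released. The {\it entry} of the switch is $x$, and its {\it exit} is $y$.

\medskip\noindent{\bf Color switches.} The core is a pair of colors $\alpha,\beta$. Take random vertices $u,u'$, and put $v=u\cdot\alpha$ and $v'=u'\cdot\beta$. We install the edges $uv'$ and $u'v$, and flipping replaces them by $uv$ and $u'v'$. In the leaf case, $v$ and $v'$ are leaves. In the path case, the edges lie on a path $uv'wvu'$, where $w$ will be chosen later. The colors $\chi(uv')$ and $\chi(u'v)$ are released; they are the entry and the exit.

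\medskip\noindent{\bf End switches.} These are needed only in the path case, with one core for each $i\in\{1,2\}$. Let $x_1,\dots,x_r$ be the images of the neighbors of $t_i$ other than $\ell_i$, and let $p$ be the embedded end of $I_i$. The core consists of a rainbow path with four vertices and ends $e,e'$, together with $r$ further colors $b_1,\dots,b_r$. Take random vertices $v,m$ and random colors $a,b$. Put $u=e'\cdot a$, $y=u\cdot b$ and $h=r+2$. Let $z_0z_1\cdots z_{2h}$ be the walk from $z_0=e$ with successive colors
\[
b,\ \chi(mp),\ b_1,\ \chi(vx_1),\ \dots,\ b_r,\ \chi(vx_r),\ \chi(vm),\ a.
\]
For $1\le j<h$, the vertices $z_j$ and $z_{2h-j}$ will later be joined by a path of length two, which we denote by $\sim$. We install the first of the following paths, and flipping replaces it by the second:
\begin{gather*}
u\,y\,m\,v\,z_{2h}\,z_{2h-1}\sim z_1z_2\sim z_{2h-2}z_{2h-3}\sim\cdots z_h,\\
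u\,e'\cdots e\,z_1\sim z_{2h-1}z_{2h-2}\sim z_2z_3\sim\cdots z_h.
\end{gather*}
These paths have the same ends and the same length. The first uses the even-numbered edges of the walk, and the second uses the odd-numbered edges. So the flip releases exactly the vertices $v,z_{2h},m,y$ and the colors of $vz_{2h},vx_1,\dots,vx_r,pm,my$. We use these at once, embedding $t_i$ at $v$, $\ell_i$ at $z_{2h}$, and the first two interior vertices of $I_i$ at $m$ and $y$. The exit is $y$, and there is no entry.

\medskip
The {\it elements of a switch} are its installed vertices and colors, excluding those to be chosen later. There are at most $4D$ of them. Each is an injective function of one of the random choices when the others are fixed (for $z_j$ and $\chi(vz_{2h})$, use $b$). Hence, for any core,
\begin{equation}\label{spread}
\text{each element of a random switch takes any given value with probability at most $1/n$.}
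\end{equation}

Call a core {\it sound} if its own elements are defined and distinct, and a random switch belonging to it is defined and has distinct elements with probability at least $0.999$.

\begin{lemma}\label{sound}
A core made from independent random vertices and colors is sound with probability at least $1/2$.
\end{lemma}
\begin{proof}
Choose both the core and the switch at random. Each of the $O(D)$ operations involved combines a regular vertex or a color with a vertex which, given the former, takes each value with probability at most $1/n$. So something is undefined with probability $O(D\delta)$.

Each coincidence between two elements is either impossible by properness, or determines one random choice from the others. Within the core this is clear. For a link switch, use $e'$, $m$ or $b$, noting that $\chi(xm)=\chi(my)$ forces $x=y$. For a color switch, use $u'$ or $\alpha$. For an end switch, $z_j=z_{j+2}$ forces two consecutive colors of the walk to agree. If $j'\ge j+3$, then $z_j=z_{j'}$ determines one of $a,b,b_1,\dots,b_r$, since any three consecutive edges of the walk include one of these colors. For the other coincidences, use $e$, $e'$, $a$, $b$ or $m$. The total failure probability is $O(D\delta+D^2/n)$, and Markov's inequality completes the proof.
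\end{proof}

\subsection*{Chains}

For switches $\sigma,\sigma'$ and an element $\gamma$, write $\sigma\via{\gamma}\sigma'$ if the exit of $\sigma$, the {\it connector} $\gamma$ and the entry of $\sigma'$ are, in some order, the two ends and the color of an edge. Any two of these determine the third. Writing $\LL$ and $\CC$ for link and color switches, an {\it ordinary chain} has the form
\[
\CC\via{p}\LL\via{g_1}\LL\via{c_1}\LL\via{g_2}\LL\via{c_2}\LL\via{g_3}\LL\via{c_3}\LL\via{g_1'}\LL\via{c_4}\LL\via{g_2'}\LL\via{q}\CC.
\]
The vertices $p,q$ and the colors $c_j$ are {\it prescribed}. The colors $g_j,g_j'$ are the entries and exits of three {\it auxiliary} color switches; the color $g_3'$ is not used. The {\it final chain} has the form
\[
\ast\via{g_1}\LL\via{c_1}\LL\via{g_2}\LL\via{q}\CC\via{y}\LL\via{c_2}\LL\via{g_1'}\LL\via{c_3}\LL\via{g_2'}\LL\via{x}\CC.
\]
Again $q$ and the $c_j$ are prescribed, and the $g_j,g_j'$ come from two auxiliary color switches. In the leaf case, $\ast$ is a link switch, and $x,y$ are the entry and exit of an auxiliary link switch. In the path case, $\ast$ is an end switch for $I_1$, $y$ is the exit of an auxiliary end switch for $I_2$, and the vertex $x$ is prescribed.

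Put $\zeta=10^{-4}$ and $w_i=100\cdot2^i$, and choose $L$ with $n^{1-30\zeta}\le w_L\le2n^{1-30\zeta}$. For $0\le i\le L$, {\it level} $i$ has fifteen {\it classes} of $w_i$ cores, one class for each switch of an ordinary chain, including the auxiliary ones. The {\it final level} has a class consisting of one core for each switch of the final chain, again including the auxiliary ones. By Lemma~\ref{sound}, we may choose all these cores greedily to be sound and pairwise disjoint.

The following lemma is the heart of the proof.

\begin{lemma}\label{chains}
There are a set $Z$ of $O(w_L)$ elements, containing all the cores, and a family of $O(n^{1-\zeta}\log n)$ pairwise disjoint switches avoiding $Z$, at least one for each core, with the following property. Take any level, and mark at least a hundredth of the cores in each of its classes. Then, for any prescribed connectors outside $Z$, the family contains a chain for that level, with its auxiliary switches, which uses one marked core from each class.
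\end{lemma}

We first show how this finishes the embedding.

\begin{proof}[Proof of Lemma~\ref{large}]
Put $d_0=0$, and $d_i=2^i$ for $i\ge1$. At level $i$ we will use $w_i-d_i$ chains. Let
\[
R=\sum_{i=0}^L(w_i-d_i),\qquad Q=10\sum_{i=0}^Ld_i,\qquad B=R/2-Q,
\]
and note that $B$ is an integer with $B\ge w_L/2$.

Install all the switches of Lemma~\ref{chains} in separate slots. Use further slots to place the vertices of $Z$ outside the cores, and one edge of each color of $Z$ outside the cores. In the leaf case, make a hole at the vertex $e'$ of each link core $(e,e')$, and make $R-Q$ further holes. In the path case, make $B$ holes with $61$ interior vertices and $Q$ holes with $63$. There are more than enough slots for all this. The other core elements are set aside.

Embed the rest of $U$ greedily, avoiding $Z$, and leaving out only the holes and, in the path case, $t_1,t_2,\ell_1,\ell_2$. This is possible because each vertex has at most $D$ embedded neighbors, each of which rules out $O(n/D^3)$ choices.

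Call an element {\it spare} if it is unused and lies in no core or released path. We count the elements that will be spare once $F=T-U$ is embedded. The color cores contain $10R+Q+8$ colors. In the leaf case there are $10R+Q+10$ link cores, so by~(\ref{count}) there will be $R-Q+1$ spare vertices and $R-Q+3$ spare colors. In the path case there are $10R+Q+8$ link cores. Writing $r_i=\deg(t_i)-1$, we have the following totals.
\[
\begin{array}{l|l|l}
&\text{vertices}&\text{edges or colors}\\\hline
\text{still missing from }T&61B+63Q+32&62B+64Q+32+r_1+r_2\\
\text{held in cores}&60B+63Q+32&60B+63Q+30+r_1+r_2
\end{array}
\]
So there will be $B+1$ spare vertices and, again, $R-Q+3$ spare colors.

Let $V'$ and $S'$ be the sets of vertices and colors that are spare now, and let $H$ be the graph they span. By the above, both have size at least $|F|+w_L/2\ge|F|+\theta n$. Start with the constant weight $1/|V'|$, and correct it using Lemma~\ref{balance} with $\alpha,\beta=O(D^{-3})$. This gives $\pi$ with $\pi[u]=1$ for all $u\in V'$, and $\pi[c]=|V'|/|S'|$ for all $c\in S'$. The set $U$ is a union of at most three subtrees, and at most $2D^2+1$ edges leave it. So Lemma~\ref{bulk} extends the embedding to $F$.

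Now go through the levels $i=L,\dots,0$. At level $i$ we perform $w_i-d_i$ {\it rounds}. In each round, we mark the cores not yet absorbed, prescribe vertices $p,q$ and four spare colors, and take an ordinary chain from Lemma~\ref{chains}. We flip its fifteen switches, and add the eleven edges given by its arrows. Three released colors remain unused, so the number of spare colors falls by one. After the last round of the level, we flip one switch for each remaining core of that level. This releases $10d_i$ links and $10d_i$ colors.

It remains to specify $p$ and $q$. In the leaf case, $p$ is the embedded vertex of a hole outside the cores, and $q$ is a spare vertex. Each new edge joins a hole to an unused vertex, so the round fills the hole at $p$ and uses up $q$, together with all ten released links.

In the path case, a round joins $p$ to $q$ by a path with $30$ interior vertices. Assign a spare vertex to the middle of each hole with $61$ interior vertices. Assign each link released at the end of a level to the middle of a hole with $63$ interior vertices. Each hole is then filled in two rounds.

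Before any round, let $R'$ be the number of rounds to come, and let $Q'$ be the number of links still to be released at the ends of levels. Then $R'>2Q'$. This is clear at level $0$, and at level $i\ge1$ we have $R'>99\cdot2^i-98\ge40\cdot2^i-40=2Q'$. There are $R'-Q'+3\ge4$ spare colors. In the leaf case there are $R'-Q'$ available holes and one more spare vertex than this, and in the path case there are $R'-2Q'$ available pairs $(p,q)$. None of these elements lies in $Z$, and at least $d_i+1\ge w_i/100$ cores remain in each class. So every round can be performed.

After level $0$, three colors and one vertex are spare. Prescribe these colors as $c_1,c_2,c_3$ in the final chain. In the leaf case, let $q$ be the spare vertex. Flipping the switches and adding the ten edges fills every hole, and leaves unused only the entry of the first switch and the exit of the last. In the path case, let $q$ and $x$ be the far ends of $I_1$ and $I_2$. The two end switches embed $t_1,\ell_1,t_2,\ell_2$ and two vertices of each special hole. The chain completes $I_1$ with three links, and $I_2$ with five. In both cases we have a rainbow copy of $T$.
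\end{proof}

\begin{proof}[Proof of Lemma~\ref{chains}]
We first study chains of random switches, and then show that a sparse sample contains them.

\medskip\noindent{\bf Random chains.} Fix all the connectors $\gamma_1,\dots,\gamma_K$ of a chain, where $K\le11$. Let $\nu_0,\dots,\nu_K$ be measures of mass at most $1$ on switches of the appropriate kinds, each satisfying~(\ref{spread}). Choose $\sigma_0$ according to $\nu_0$. Given $\sigma_{j-1}$, choose $\sigma_j$ to be any given $\sigma$ satisfying $\sigma_{j-1}\via{\gamma_j}\sigma$ with probability $n\nu_j(\sigma)$. These switches all have the same entry, so the probabilities sum to at most $1$. With the remaining probability, the process dies.

By induction and~(\ref{spread}), the law of $\sigma_j$ is at most $\nu_j$. At step $j$, the required entry is undefined with probability at most $\delta$, and takes each value with probability at most $1/n$. So, if $|\nu_j|$ denotes the mass of $\nu_j$,
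\begin{equation}\label{die}
\Pr(\text{the process dies at step }j)\le\delta+1-|\nu_j|.
\end{equation}
For $i<j$, the probability that $\sigma_i$ and $\sigma_j$ share an element is at most
\[
\lambda_{ij}=n^{j-i}\sum\nu_i(\sigma_i)\cdots\nu_j(\sigma_j),
\]
where the sum is over all $\sigma_i\via{\gamma_{i+1}}\cdots\via{\gamma_j}\sigma_j$ in which $\sigma_i$ and $\sigma_j$ share an element. The only connectors on which $\lambda_{ij}$ depends are $\gamma_{i+1},\dots,\gamma_j$. Summing over all values of one of these, say $\gamma_h$, removes the constraint between $\sigma_{h-1}$ and $\sigma_h$. The result is at most $n$ times the probability that $\sigma_i$ meets $\sigma_j$ in two independent processes, started at positions $i$ and $h$. By~(\ref{spread}),
\begin{equation}\label{once}
\sum_{\gamma_h}\lambda_{ij}\le(4D)^2\qquad(i<h\le j).
\end{equation}

\medskip\noindent{\bf The set $Z$.} Take two consecutive positions $j-1,j$ at some level, and let $\nu_{j-1},\nu_j$ be the laws of random switches belonging to uniformly chosen cores of the two classes. Call an element {\it bad} if using it as $\gamma_j$ makes $\lambda_{j-1,j}>10^{-7}$, for some level and some $j$. By~(\ref{once}), there are $O(D^2\log n)$ bad elements. Let $Z$ consist of these and the elements of the cores.

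A switch is {\it valid} if it is defined, and its elements are distinct and avoid $Z$. For each core, a random switch is valid with probability at least $0.998$. From now on, given a marking, $\nu_j$ is the law of a random switch belonging to a uniformly chosen marked core of the $j$th class, restricted to valid switches. Call a marking together with a sequence of connectors {\it good} if, with probability at least $1/2$, the process survives and produces pairwise disjoint switches.

\medskip\noindent{\bf Sampling.} Let $M$ be a multiple of $w_L$ with $n^{1-\zeta}\le M\le2n^{1-\zeta}$. For each class, draw $M$ independent random switches, the same number for each core. There are $M'=O(M\log n)$ samples in all. Keep those valid samples that meet no other valid sample. We claim that, with high probability,
\begin{enumerate}
\item[(i)] each core keeps at least half of its samples, and
\item[(ii)] for every good marking and sequence of connectors, there are kept switches $\sigma_0\via{\gamma_1}\cdots\via{\gamma_K}\sigma_K$ belonging to marked cores of the corresponding classes.
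\end{enumerate}

For (i), draw the samples of the given core last; there are at least $n^{29\zeta}/2$ of them. Each meets an earlier valid sample with conditional probability at most $(4D)^2M'/n\le n^{-\zeta/2}$. By Chernoff's inequality, we may assume that at most a hundredth are invalid, and that a proportion at most $2n^{-\zeta/2}$ meet earlier valid samples. The other samples are pairwise disjoint, so each offending sample spoils at most $4D$ of them. This proves (i).

For (ii), fix a good choice, and let $Y$ count the sequences in question. The expected number of such sequences of pairwise disjoint valid samples is at least $\frac12(M/100)^{K+1}n^{-K}$. Each is met by another valid sample with conditional probability $O(D^2M'/n)\le1/2$. So $\mathbb EY\ge n^{1-13\zeta}$.

A kept switch is determined by its entry, and also by its exit, so the sequences counted by $Y$ are pairwise disjoint. Changing one sample therefore changes $Y$ by at most $4D+1$. Since $(4D+1)^2M'\le n$, McDiarmid's inequality gives
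\[
\Pr(Y=0)\le\exp(-n^{1-26\zeta}).
\]
There are only $\exp(O(n^{1-30\zeta}))$ choices of level, marking and connectors, so (ii) follows. Fix an outcome satisfying (i) and (ii), and let the kept switches be our family.

\medskip\noindent{\bf Choosing the auxiliary switches.} Suppose we are given a marking, and prescribed connectors outside $Z$. In each auxiliary class, fix a marked core, and choose one of its kept switches uniformly and independently. By (ii), it is enough to show that some outcome gives a good sequence of connectors.

Consider positions $i<j$. Suppose first that some auxiliary switch supplies exactly one of $\gamma_{i+1},\dots,\gamma_j$. By (i), this connector is uniform on at least $n^{29\zeta}/4$ values, independently of the others in the interval. So~(\ref{once}) gives $\mathbb E\lambda_{ij}\le n^{-\zeta}$. Inspecting the two forms of chain, we see that there are only two other possibilities.

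The first is that $j=i+1$ and $\gamma_j$ is prescribed. Then $\gamma_j$ is not bad, so $\lambda_{ij}\le100^2\cdot10^{-7}=10^{-3}$.

The second is that $(i,j)=(0,10)$ in the final chain of the leaf case. Here $\sigma_0$ is a link switch and $\sigma_{10}$ is a color switch. Given the core, the exit of a link switch and either of its colors determine both random choices. So, once $\sigma_1,\dots,\sigma_{10}$ are fixed, the possible $\sigma_0$ that share a color with $\sigma_{10}$ have $\nu_0$-measure $O(1/n^2)$. Similarly, the entry of a color switch and any one of its vertices determine both random choices. So, once $\sigma_0,\dots,\sigma_9$ are fixed, the possible $\sigma_{10}$ that share a vertex with $\sigma_0$ have $\nu_{10}$-measure $O(1/n^2)$. Hence $\lambda_{0,10}=O(1/n)$.

Combining these estimates with~(\ref{die}), we can choose the auxiliary switches so that the process dies or repeats an element with probability at most
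\[
12(\delta+0.002)+11\cdot10^{-3}+O(n^{-\zeta})<\frac12.
\]
This proves Lemma~\ref{chains}, and with it Theorem~\ref{main}.
\end{proof}

\end{document}
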